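\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}\newcommand{\ind}{\mathbf 1}\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\gap}{gap}\DeclareMathOperator{\var}{Var}\DeclareMathOperator{\erf}{erf}

\begin{document}
\title[Cutoff profile for $\nabla\varphi$ interfaces]{Cutoff profile and spectral gap for the Gibbs sampler of $\nabla\varphi$ interfaces with non-convex potential}
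\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat-bath dynamics of a one-dimensional $\nabla\varphi$ interface of length $N$ whose potential is a bounded perturbation of a convex function. No growth or smoothness condition is imposed, and hard constraints are allowed. We prove that the distance to equilibrium converges to an explicit Gaussian profile in a window of order $N^2$ around $\pi^{-2}N^2\log N$, and that the spectral gap equals $1-\cos(\pi/N)$ for all large $N$. Cutoff was previously known for convex potentials of polynomial growth, without an estimate of the window. The proof also gives the cutoff profile of the Beta adjacent walk on the simplex for every positive parameter.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Model and results}
Let $J=(v_-,v_+)$ be an open interval containing $0$, possibly unbounded. We write $V\in\cV$ if $V=+\infty$ outside $J$ and $V=V_0+\psi$ on $J$, where
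\begin{enumerate}[(i)]
\item $V_0:J\to\R$ is convex, and is not affine if $J=\R$;
\item $\psi$ is bounded and measurable.
\end{enumerate}
An interface is an element of
$$\Omega_N=\{x\in\R^{N+1}:\ x_0=x_N=0,\ \ \eta_k=(\nabla x)_k:=x_k-x_{k-1}\in J\text{ for }1\le k\le N\}.$$
The equilibrium measure $\pi_N$ has density proportional to $e^{-H}$, with $H(x)=\sum_kV(\eta_k)$. It is insensitive to the addition of an affine function to $V$. We use this freedom to assume that $e^{-V}$ is a centered probability density, and we call $\sigma^2$ its variance.

The Gibbs sampler $X(t)$ resamples each of $x_1,\dots,x_{N-1}$ at rate one from its conditional law under $\pi_N$. Its generator is $\cL=\sum_k(\mathcal Q_k-1)$, where $\mathcal Q_k$ is the conditional expectation given all heights but $x_k$. We denote by $P^x_t$ the law of $X(t)$ started from $x$, by $\gap_N$ the spectral gap of $\cL$ in $L^2(\pi_N)$, and we set
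$$d_N(t)=\sup_{x\in\Omega_N,\ |x|_\infty\le N}\|P^x_t-\pi_N\|_{TV},\qquad T_N(\gep)=\inf\{t:d_N(t)<\gep\}.$$
Let $\lambda_N=1-\cos(\pi/N)$. Caputo, Labb\'e and Lacoin \cite{CLL22} proved that if $V:\R\to\R$ is convex, non-affine and of polynomial growth, then $\gap_N=\lambda_N$ and $T_N(\gep)\sim\log N/(2\lambda_N)$.

Our first result gives the distance to equilibrium from each initial condition. Let $S_t=e^{t\Delta/2}$, where $\Delta$ is the discrete Laplacian with zero boundary condition, and let $\erf(u)=\frac2{\sqrt\pi}\int_0^ue^{-v^2}\dd v$.

\begin{theorem}\label{th:main}
For every $V\in\cV$ and $c>0$,
$$\lim_{N\to\infty}\ \sup_{x\in\Omega_N,\,|x|_\infty\le N}\ \sup_{t\ge cN^2\log N}\left|\,\|P^x_t-\pi_N\|_{TV}-\erf\left(\frac{|\nabla S_tx|_2}{2\sqrt2\,\sigma}\right)\right|=0.$$
\end{theorem}

\begin{corollary}\label{cor:main}
Let $V\in\cV$ and $b=\frac\pi2\int_0^1\min\{1,v_+u,|v_-|(1-u)\}\sin(\pi u)\dd u$, so that $b=1$ when $J=\R$. For every $s\in\R$,
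$$\lim_{N\to\infty}d_N\Big(\frac{\frac12\log N+s}{\lambda_N}\Big)=\erf\Big(\frac{be^{-s}}\sigma\Big).$$
Equivalently, for every $\gep\in(0,1)$,
$$T_N(\gep)=\frac{N^2}{\pi^2}\Big(\log N+2\log\frac b{\sigma\erf^{-1}(\gep)}+o(1)\Big).$$
\end{corollary}

Thus the potential first appears in the term of order $N^2$, and only through $\sigma$ and $J$. Our second result concerns the spectrum. The function $f_N(x)=\sum_k\sin(k\pi/N)x_k$ satisfies $\cL f_N=-\lambda_Nf_N$ for every $V$.

\begin{theorem}\label{th:gap}
Let $V\in\cV$ and $\gep\in(0,1)$. For $N$ large enough, the spectrum of $-\cL$ on the orthogonal complement of $\{1,f_N\}$ lies in $[(2-\gep)\lambda_N,\infty)$. In particular $\gap_N=\lambda_N$, and this eigenvalue is simple. If $V$ is convex, then $\gap_N=\lambda_N$ for all $N\ge2$.
\end{theorem}

\begin{remark}
Without convexity, $N$ has to be large. Take $V(u)=u^2-B\,\ind\{\mathrm{dist}(u,\{-2,0,1\})<1/10\}$. As $B\to\infty$, the law of $\eta$ under $\pi_3$ concentrates near $(0,0,0)$ and near the permutations of $(-2,1,1)$. Both regions keep a positive mass and no single update connects them, so $\gap_3\to0$.
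\end{remark}

The potential $V(u)=\alpha u+(1-\alpha)\log(1+u)$ on $J=(-1,\infty)$ makes $(x_k+k)_k$ the adjacent walk on the simplex with Beta$(\alpha,\alpha)$ resampling. It belongs to $\cV$ only for $\alpha\ge1$. Cutoff was proved for these values in \cite{CLL20}, where it is conjectured for all $\alpha>0$.

\begin{theorem}\label{th:simplex}
Theorem \ref{th:main} and Corollary \ref{cor:main} hold for this potential for every $\alpha>0$. The limit profile is $\erf(\sqrt\alpha\,e^{-s}/2)$.
\end{theorem}

\subsection{Related works}
The upper bounds in \cite{CLL20,CLL22} follow the approach of \cite{Lac16a}. They use monotone couplings, the FKG inequality and censoring, and \cite{CLL22} points out that perturbations of convex potentials are out of their reach. From these works, and from \cite{Wil04}, we keep the observation that the mean height solves the heat equation, together with the idea of studying a skeleton of the interface. Convexity enters our proof through elementary estimates on a single update or on systems of bounded size.

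For the Gaussian potential, Ganguly and Gheissari \cite{GG} proved cutoff in two dimensions. Bristiel \cite{Bri26} obtained the mixing profile on general graphs from super-harmonic initial conditions, which overlaps with our results when $V$ is quadratic. For the exclusion process, Gaussian profiles are known on the circle \cite{Lac16b}, on higher dimensional tori \cite{Che26}, and with reservoirs \cite{GJMM}, where the relative entropy method is used. Cutoff on general graphs is studied in \cite{HKS26}. Those proofs exploit structures that are not available here, such as Gaussianity, order, negative dependence, or a logarithmic Sobolev inequality.

Diffusive functional inequalities for conservative dynamics go back to \cite{LY93}. For Langevin dynamics with a perturbation of a strictly convex potential see \cite{Cap03,MO13}, and for pair resampling dynamics see \cite{Cap08}. The identity $\gap_N=\lambda_N$ for the Beta walk with any $\alpha>0$ is a special case of recent results of Caputo, Quattropani and Sau \cite{CQS26}. We do not address higher dimensional interfaces, nor general unbounded perturbations of convex potentials.

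\subsection{Overview}
Section \ref{sec:tools} collects basic estimates and proves a Poincar\'e inequality with constant $O(n^2)$ on blocks of length $n$, uniformly in the slope. In Section \ref{sec:reg} we show that after a time $O(N^2)$ the interface is nearly flat on all scales above $N^{1/20}$. Section \ref{sec:density} is the core of the proof. It shows that once $|\nabla S_tx|_2$ is bounded, most of the mass of $P^x_{t+N^2}$ has a bounded density with respect to $\pi_N$. In Section \ref{sec:proofs} we compare the dynamics of such densities with an Ornstein--Uhlenbeck process and deduce the theorems.

\section{Main tools}\label{sec:tools}

Constants $c,C>0$ depend only on $V$ unless indicated, and $N$ is large. We write $\pi=\pi_N$ for the measure when no confusion is possible, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\pi)$, and $\cE(f)=\sum_k\|f-\mathcal Q_kf\|^2$. We fix $\delta\in(0,1)$ with $[-4\delta,4\delta]\subset J$. Derivatives of convex functions are right derivatives.

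\subsection{The resampling law}
Set $\bar\eta_k=(\eta_k+\eta_{k+1})/2$. An update at $k$ replaces $x_k$ by $\frac12(x_{k-1}+x_{k+1})+U$, that is, $(\eta_k,\eta_{k+1})$ by $(\bar\eta_k+U,\bar\eta_k-U)$. If $\bar\eta_k=a$, the variable $U$ has the even density $\theta_a(u)\propto e^{-V(a+u)-V(a-u)}$. Let
$$W_a(u)=V_0(a+u)+V_0(a-u)-2V_0(a).$$

\begin{lemma}\label{lem:noise}
Uniformly in $a\in J$, for $r,p>0$, $\gep\in(0,\frac12)$ and integers $q\ge1$:
\begin{enumerate}[(a)]
\item $\P(|U|>|a|+r)\le Ce^{-cr}$;
\item $\E U^{2q}\le(1-c_q)a^{2q}+C_q$ with $c_q>0$;
\item $\E W_a(U)\le C$ and $\P((1-\gep)p\le|U|\le p)\le C\gep$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to constant factors, $\theta_a$ equals the probability density proportional to $e^{-W_a}$, which is even and nonincreasing on $\R_+$. If $J\ne\R$ then $|U|\le|a|+C$. Otherwise $W_a'(|a|+r)\ge V_0'(r)-V_0'(-r)\ge c$ for $r\ge C$. This proves (a). Unimodality and (a) give $\P(|U|\le|a|/2)\ge c$ for $|a|\ge1$. Hence $\E U^{2q}\le(1-c)a^{2q}+C_q(1+|a|)^{2q-1}$, which implies (b). The first bound in (c) follows from $W_a(u)\le uW_a'(u)$ and an integration by parts, and the second from unimodality.
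\end{proof}

\subsection{Moment estimates}
Let $y_k=x_k-h$ for a constant $h$. Expanding in even powers of $U$ and using Lemma \ref{lem:noise}(b), we get
\begin{equation}\label{eq:sub}
\cL y_k^{2q}\le\tfrac12\Delta(y^{2q})_k+C_q(1+|y_{k-1}|+|y_{k+1}|)^{2q-2}.
\end{equation}
For $q=1$ we have more precisely $\cL y_k^2=\frac12\Delta(y^2)_k-\bar\eta_k^2+\E U_k^2$, where $U_k$ has density $\theta_{\bar\eta_k}$. Given weights $w_k\ge0$, put $\bar w_k=w_k+w_{k+1}$. Then
$$\cL\sum_kw_k\eta_k^2=\sum_k\bar w_k\Big(\E U_k^2-\frac{(\eta_{k+1}-\eta_k)^2}4\Big)-\frac12\sum_k(w_{k+1}-w_k)(\eta_{k+1}^2-\eta_k^2).$$
Since $\E U_k^2\le(1-c_1)\bar\eta_k^2+C$, the function $Q=\sum_{k=1}^{N-1}\bar w_ky_k^2+\frac{c_1}2\sum_{k=1}^Nw_k\eta_k^2$ satisfies
\begin{equation}\label{eq:Q}
\cL Q\le\sum_kw_k(C-c\eta_k^2)+\frac12\sum_k\bar w_k\Delta(y^2)_k-\frac{c_1}4\sum_k(w_{k+1}-w_k)(\eta_{k+1}^2-\eta_k^2).
\end{equation}

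Let $e_j(k)=\sqrt{2/N}\sin(jk\pi/N)$, $\mu_j=1-\cos(j\pi/N)$ and $\hat x_j=\sum_ke_j(k)x_k$. Note that $\mu_1=\lambda_N$ and $\mu_j\asymp j^2/N^2$. As $U$ is symmetric, $\cL x_k=\frac12\Delta x_k$. Thus $\cL\hat x_j=-\mu_j\hat x_j$ and $\E X(t)=S_tx$. The jump $\xi_k$ of $x_k$ at an update satisfies $\E[\xi_k^2\mid\eta]\le C(1+\eta_k^2+\eta_{k+1}^2)$.

\begin{lemma}\label{lem:var}
For all $x\in\Omega_N$, $t\ge0$ and $j$, with $B=N^3+|x|_2^2$,
$$\var\hat X_j(t)\le\frac{CB}N,\qquad\frac1{N^2}\int_t^{t+N^2}\var\hat X_j(s)\dd s\le\frac{CB}{N^3\mu_j}.$$
\end{lemma}
\begin{proof}
With $w\equiv1$ and $h=0$, \eqref{eq:Q} gives $\cL Q\le CN-c|\eta|_2^2\le CN-c'N^{-2}Q$. Hence $\E Q(X(t))\le CB$, and then $\int_t^{t+N^2}\E|\eta(s)|_2^2\dd s\le CB$ for all $t$. The bracket of the martingale $e^{\mu_jt}\hat X_j(t)$ yields
$$\var\hat X_j(t)\le\frac CN\int_0^te^{-2\mu_j(t-s)}\big(N+\E|\eta(s)|_2^2\big)\dd s.$$
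Both bounds follow by cutting time into intervals of length $N^2$.
\end{proof}

\subsection{Tilted measures}
The set of $\beta$ such that $e^{\beta u-V(u)}$ is integrable is a nonempty open interval. As for any regular exponential family, each $a\in J$ is therefore the mean of exactly one probability measure $\nu_a\propto e^{\beta u-V(u)}\dd u$. Let $\sigma_a^2$ be its variance. Let $\pi_{n,a}$ be the law of $n$ independent variables of law $\nu_a$ conditioned to have sum $na$; it does not depend on the tilt used. Let $q_n$ be the $n$-fold convolution of $e^{-V}$.

\begin{lemma}\label{lem:tilt}
There is $n_0$ such that, uniformly in $a,a'\in J$ and $n\ge n_0$:
\begin{enumerate}[(a)]
\item the standardized moments of $\nu_a$ of each order are bounded, and $|\sigma_a-\sigma_{a'}|\le C|a-a'|$;
\item the density of the standardized sum of $n$ independent variables of law $\nu_a$ is bounded, and converges uniformly to the standard Gaussian density as $n\to\infty$;
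\item under $\pi_{n,a}$, any $m\le3n/4$ of the variables have a density at most $C$ with respect to $\nu_a^{\otimes m}$;
\item $q_n\le Cn^{-1/2}$, and $q_n(s)\ge cn^{-1/2}e^{-Cs^2/n}$ for $|s|\le\delta n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The density of $\nu_a$ is within constant factors of a log-concave probability density. The two variances are then comparable, and the two means differ by $O(\sigma_a)$. By the standard bound for log-concave densities on $\R$, the standardized density of $\nu_a$ is at most $Ce^{-c|z|}$. This bounds the moments. Moreover $\dd\sigma_a/\dd a$ is half the standardized third moment, so (a) holds. The same bound controls, uniformly in $a$, the $L^2$ norm of the characteristic function and its distance from $1$ in modulus away from the origin. The Fourier proof of the local limit theorem \cite[Ch.~VII]{Pet75} then gives (b).

The density in (c) is the ratio of the density of a sum of $n-m$ variables to that of a sum of $n$ variables at its mean, so (c) follows from (b). For (d), note that $q_n(na)$ is $e^{-nI(a)}$ times the density at $na$ of the sum under $\nu_a$, where the Cram\'er transform $I$ satisfies $0\le I(a)\le Ca^2$ on $[-\delta,\delta]$.
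\end{proof}

\subsection{A Poincar\'e inequality}
The proof of the next result is a recursion on scales in the spirit of \cite{LY93}.

\begin{proposition}\label{prop:poinc}
For all $n\ge2$, $a\in J$ and $f\in L^2(\pi_{n,a})$, we have $\var f\le Cn^2\cE(f)$, where both sides refer to $\pi_{n,a}$. If $V$ is convex, $Cn^2$ can be replaced by $1/\lambda_n$.
\end{proposition}
\begin{proof}
Let $\vartheta(n)$ be the best constant valid for all $a$.

\emph{Step 1: fixed $n$.} Suppose first that $V$ is convex. The conditional law of a height then increases with both neighbors in the likelihood ratio order, as in \cite{CLL22}. Couple two processes $X,X'$ through the quantiles of these laws, and compare both laws with those given by the maxima and by the minima of the neighbors. After an update at $k$, the mean of $|X_k-X_k'|$ is at most $\frac12(|X_{k-1}-X'_{k-1}|+|X_{k+1}-X'_{k+1}|)$. So the distance $\sum_k\sin(k\pi/n)|X_k-X'_k|$ contracts in mean at rate $\lambda_n$, and $\var(e^{t\cL}f)\le C_fe^{-2\lambda_nt}$ for Lipschitz $f$. Such functions are dense, and the spectral theorem gives $\vartheta(n)\le1/\lambda_n$. For general $V$, the measures associated with $V$ and $V_0$ have densities within a factor $e^{Cn}$ of each other. The Holley--Stroock comparison gives $\vartheta(n)<\infty$.

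\emph{Step 2: two nearly independent sums.} Let $A=\{1,\dots,\lfloor n/2\rfloor\}$, and choose $A'$ with $|A'|=|A|$ and $|A\cap A'|=\lfloor n/4\rfloor$. Put $w=(\sigma_a\sqrt n)^{-1}\sum_{k\in A}(\eta_k-a)$ and define $w'$ likewise from $A'$. The pair $(w,w')$ is exchangeable, so $Kg(w)=\E[g(w')\mid w]$ is self-adjoint. We claim that its norm $\rho$ on centered functions tends to $0$ as $n\to\infty$, uniformly in $a$.

Given $w$, the variables in $A$ and in $A^c$ have independent laws of the type $\pi_{m,a'}$, with $|a'-a|\le C\sigma_a|w|/\sqrt n$. By exchangeability $\E[w'\mid w]=O(|w|/n)$. By Lemma \ref{lem:tilt}(a,c), $\var(w'\mid w)\le C(1+w^2/n)$. Thus $\Psi=1+w^2$ satisfies $K\Psi\le C+C\Psi/n$. Let $B=\{|w|\le r\}$. From $(Kg)^2\le K\Psi\cdot K(g^2/\Psi)$ we obtain
$$\|\ind_{B^c}Kg\|^2\le C(r^{-2}+n^{-1})\,\E[\Psi K(g^2/\Psi)]\le C'(r^{-2}+n^{-1})\|g\|^2.$$
Now apply Lemma \ref{lem:tilt}(b) to the four sums determined by $A$ and $A'$. In the Gaussian limit $w$ and $w'$ are independent, so their joint density divided by the product of the marginals tends to $1$ uniformly on $B\times B$. For centered $g$ of norm one, we deduce
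$$|\langle g\ind_B,K(g\ind_B)\rangle|\le(\E g\ind_B)^2+o(1)\le Cr^{-2}+o(1).$$
Letting $n\to\infty$ and then $r\to\infty$ proves the claim.

\emph{Step 3: recursion.} Let $P,P'$ be the conditional expectations given $w,w'$, and let $\tau$ be an involution of the indices mapping $A$ onto $A'$. Then
$$(1-\rho)\var f\le\|f-Pf\|^2+\|f-P'f\|^2,\qquad\|f-P'f\|\le\|f-Pf\|+\|f-f\circ\tau\|.$$
By tensorization, $\|f-Pf\|^2\le\max\{\vartheta(\lfloor n/2\rfloor),\vartheta(\lceil n/2\rceil)\}\cE(f)$. The walk on permutations performing each adjacent transposition $\tau_k$ at rate $\frac12$ has gap $\lambda_n$ \cite{Bac94}. Since $\mathcal Q_kf$ is invariant under $\tau_k$, the average $\bar f$ of $f$ over all permutations satisfies
$$\lambda_n\|f-\bar f\|^2\le\sum_k\tfrac14\|f-f\circ\tau_k\|^2\le\cE(f).$$
Hence $\|f-f\circ\tau\|^2\le4\cE(f)/\lambda_n$. As soon as $\rho\le1/10$ we get
$$\vartheta(n)\le3\max\{\vartheta(\lfloor n/2\rfloor),\vartheta(\lceil n/2\rceil)\}+Cn^2.$$
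Since $3<4$, Step 1 and induction give $\vartheta(n)\le C'n^2$.
\end{proof}

\section{Regularity of the interface}\label{sec:reg}

Set $\Lambda=\lceil N^{1/20}\rceil$ and
$$\cR=\{x\in\Omega_N:\ |x_l-x_k|\le\delta\max(|l-k|,\Lambda)\text{ for all }k,l\}.$$

\begin{proposition}\label{prop:reg}
There is a constant $A_0$ such that, for $N$ large and $|x|_\infty\le N$, with probability at least $1-N^{-2}$ one has $X(t)\in\cR$ for all $t\in[A_0N^2,N^3]$.
\end{proposition}

The proof imitates the improvement of oscillation used for parabolic equations. Following \cite{EKY13}, we write $Y\prec B$ if $\P(Y>N^\kappa B)\le N^{-D}$ for all $\kappa,D>0$ and $N$ large, uniformly in all parameters. This relation survives union bounds over polynomially many parameters. In this section
$$L=\lceil N^{1/40}\rceil,\qquad O_i(x)=L+\max_ke^{-|k-i|/L}|x_k-x_i|.$$

\subsection{Local estimates}
\begin{lemma}\label{lem:local}
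Uniformly in $i$ and in the initial condition $x\in\Omega_N$,
$$\text{\rm(a)}\ \ \sup_{t\le2L^2}O_i(X(t))\prec O_i(x),\qquad\text{\rm(b)}\ \ \int_0^{2L^2}\sum_{|k-i|\le L}\eta_k(t)^2\dd t\prec L\,O_i(x)^2.$$
\end{lemma}
\begin{proof}
Write $O=O_i(x)$. Let $y=X-x_i$, $w_k=e^{-2q|k-i|/L}$ and $\Sigma=\sum_{k=0}^Nw_ky_k^{2q}$. We sum \eqref{eq:sub} by parts, using $\Delta w\le C_qL^{-2}w$ and $|y|^{2q-2}\le L^{-2}(y^{2q}+L^{2q})$. The boundary terms are at most $C_qO^{2q}$, and we get
$$\cL\Sigma\le C_qL^{-2}(\Sigma+N^2O^{2q}).$$
So $e^{-C_qt/L^2}(\Sigma+N^2O^{2q})$ is a supermartingale starting below $2N^2O^{2q}$. The maximal inequality, with $q$ arbitrarily large, gives $\sup_{t,k}e^{-|k-i|/L}|y_k|\prec O$ and hence (a).

For (b), let $w_k=\chi((k-i)/L)$, where $\chi\ge0$ is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Take $h=0$ if $i$ is within distance $3L$ of $\{0,N\}$, and $h=x_i$ otherwise. Let $y=X-h$ and $Y=\max_{|k-i|\le3L}|y_k|$. We have just seen that $\sup_{t\le2L^2}Y\prec O$. We sum \eqref{eq:Q} by parts. With our choice of $h$, the boundary terms involving $y$ are nonpositive, and
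$$\cL Q\le-c\sum_{|k-i|\le L}\eta_k^2+C(L+Y^2/L),\qquad0\le Q\le CLY^2.$$
Stop the process when $Y$ exceeds $N^\kappa O$. From any stopping time on, the remaining part of the stopped integral in (b) has conditional mean at most $m=CN^{2\kappa}LO^2$. By the Markov inequality applied $n$ times, this integral exceeds $2nm$ with probability at most $2^{-n}$. This proves (b).
\end{proof}

\subsection{Proof of Proposition \ref{prop:reg}}
By Lemma \ref{lem:noise}(a), an update increases $|X|_\infty$ by at most a variable with exponential tails. So $\sup_{t\le2N^3}|X(t)|_\infty$ has $L^p$ norm at most $C_pN^4$ for all $p$. For the variables below, $Y\prec B$ is consequently equivalent to $\|Y\|_p\le N^{o(1)}B$ for all $p$, and such bounds can be integrated in time.

Let $\phi(t)=1+N(L^2+t)^{-1/2}$ and $I_n=[nL^2,(n+1)L^2]$, with $nL^2\le N^3$. Suppose that, for some deterministic $m\ge1$ and uniformly in $i,n$,
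\begin{equation}\label{eq:ind}
\sup_{t\in I_n}O_i(X(t))\prec mL\,\phi(nL^2).
\end{equation}
This is true for $m=N^4$. We show that \eqref{eq:ind} then holds with $m'=1+L^{-1/10}m$ in place of $m$. For $n\le1$ this follows from Lemma \ref{lem:local}(a). By Lemma \ref{lem:local}(b), for all $n$,
\begin{equation}\label{eq:box}
\int_{I_n}\sum_{|k-i|\le L}(1+\eta_k^2)\dd t\prec m^2L^3\phi(nL^2)^2.
\end{equation}

Let $\ell=L^{4/5}$ and $z(t)=\nabla S_{\ell^2}X(t)$. We use the standard heat kernel estimate
$$|S_r(k,j)-S_r(k-1,j)|\le Cr^{-1}e^{-c|k-j|/\sqrt r},\qquad r\ge1,$$
which follows from the method of images for $r\le N^2$ and from the spectral expansion for $r>N^2$. Fix $t\ge L^2$. By Duhamel's formula, $z_k(t)=(\nabla S_{\ell^2+t}x)_k+M$, where $M$ is the terminal value of a martingale. The first term is at most $CN/\sqrt t\le C'\phi(t)$. By \eqref{eq:box}, treating separately the times $s\ge t-2L^2$,
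$$\langle M\rangle\prec\ell^{-4}L^3m^2\phi(t)^2+m^2\int_0^{t-L^2}(t-s)^{-3/2}\phi(s)^2\dd s\prec L^{-1/5}m^2\phi(t)^2.$$
By \eqref{eq:ind}, the jumps of the martingale are
$$\prec\max_{s\le t}\,(\ell^2+t-s)^{-1}mL\phi(s)\le CL^{-3/5}m\phi(t).$$
The Burkholder--Rosenthal inequality therefore gives
\begin{equation}\label{eq:z}
|z(t)-\nabla S_{\ell^2+t}x|_\infty\prec L^{-1/10}m\,\phi(t).
\end{equation}

Next, the random walk representation of $S_{\ell^2}$ shows that
\begin{equation}\label{eq:smooth}
|X_k-(S_{\ell^2}X)_k|\le C\sum_je^{-c|j-k|/\ell}|\eta_j|.
\end{equation}
With the Cauchy--Schwarz inequality this gives
$$O_i(X)^2\le CL^2(1+|z|_\infty^2)+C\ell\sum_je^{-|j-i|/L}\eta_j^2.$$
For $n\ge2$, \eqref{eq:box} and \eqref{eq:z} show that the time average of the right side over $I_{n-1}$ is $\prec(m'L\phi(nL^2))^2$. For each $\kappa>0$, we apply Lemma \ref{lem:local}(a) at the first time in $I_{n-1}$ at which $O_i\le N^\kappa m'L\phi(nL^2)$. This proves \eqref{eq:ind} for $m'$.

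After a bounded number of iterations, \eqref{eq:ind} holds with $m=1$. Take $t\in[A_0N^2,N^3]$, with $A_0\ge1$ so large that $|\nabla S_{\ell^2+t}x|_\infty\le\delta/4$. By \eqref{eq:z}, $|z(t)|_\infty\le\delta/2$ outside an event of super-polynomially small probability. Also $|X-S_{\ell^2}X|_\infty\prec L$, by \eqref{eq:ind} and the random walk representation. A union bound makes these estimates simultaneous for $t\in N^{-1}\mathbb Z$. Between two consecutive such times there are $\prec1$ updates, each of size $\prec L$. Hence
$$\sup_{t,k,l}\big(|X_l(t)-X_k(t)|-\delta|l-k|/2\big)_+\prec L.$$
Since $\Lambda\asymp L^2$, the proposition follows.\qed

\section{Upper bounds on the density}\label{sec:density}

\subsection{Proof strategy}
Throughout this section $|x|_\infty\le N$. We measure the part of $P^x_t$ whose density exceeds $e^h$ by
$$D_t(h)=\inf\{1-\pi(g):\ 0\le g\le e^h,\ g\pi\le P^x_t\},$$
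where the last inequality is between measures. This quantity is nonincreasing in $t$ and in $h$. The following two statements hold uniformly in $x$ and $t$.

\begin{proposition}\label{prop:crude}
For $t\ge(A_0+1)N^2$, we have $D_t(N^{3/2})=o(1)$.
\end{proposition}

\begin{proposition}\label{prop:warm}
Fix $a>0$. If $(A_0+1)N^2\le t\le N^3-N^2$ and $|\nabla S_tx|_2\le a$, then for every fixed $h\ge h_0(a)$,
$$D_{t+N^2}(h)\le C_ah^{-1/20}+o(1).$$
\end{proposition}

For the first statement we must remove the gradients of very large energy, however fast $V$ grows. For the second, we use that a density of entropy $h$ has a small Dirichlet form at most times, as in \cite{GPV88}. By Proposition \ref{prop:poinc}, it is then close to a function of about $h^{3/5}$ heights. Such a function has a much smaller entropy, and the argument can be repeated.

\subsection{Proof of Proposition \ref{prop:crude}}
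Let $t_0=A_0N^2$, $t_1=t_0+\Lambda^6$, $I=[t_1,t_1+3\Lambda]$ and $M=e^{\Lambda^2}$. In the first two steps we replace $U$ by $0$ whenever $|U|>|\bar\eta_k|+\Lambda$, and keep the notation $\cL$. By Lemma \ref{lem:noise}(a), with probability $1-o(1)$ this changes nothing up to time $N^3$. Let $\tau$ be the first time $t\ge t_0$ with $X(t)\notin\cR$. If $\tau>t_0$, then $|\eta|_\infty\le3\Lambda$ up to and including time $\tau$.

\emph{Step 1: absorption of the excess above a level.} We use an interaction functional of the type introduced by Glimm \cite{Gli65}. For $a\in[2\delta,\Lambda]$ set
$$m_k^\pm=(\eta_k-a)_\pm,\quad m=\sum_km_k^+,\quad\Gamma=\sum_{i,j}e^{-|i-j|/\Lambda}m_i^+m_j^-,\quad F_a=C_1\Lambda^2m-\Gamma.$$
For $C_1$ large, $\frac12C_1\Lambda^2m\le F_a\le C_1\Lambda^2m$ whenever $|\eta|_\infty\le3\Lambda$. An update at $k$ changes each of the two sums $m_k^\pm+m_{k+1}^\pm$ by $\zeta_{k,a}-\alpha_k$, where
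$$\zeta_{k,a}=(|U|-|\bar\eta_k-a|)_+,\qquad\alpha_k=m_k^+\wedge m_{k+1}^-+m_k^-\wedge m_{k+1}^+.$$
In expectation, each new sum is shared equally between $k$ and $k+1$.

Let us compute $\cL\Gamma$ on $\cR$. The equal sharing acts on the weight $e^{-|i-j|/\Lambda}$ as two reflected random walks. For $|i-j|\ge2$, this produces at least $2(\cosh(1/\Lambda)-1)\ge\Lambda^{-2}$ times the weight, because the moves suppressed at the boundary would decrease it. Terms with $i=j$ vanish before the update, and those with $|i-j|=1$ are of size at most $C\Lambda\sum_k\alpha_k$. The creation $\zeta_{k,a}$ increases $\Gamma$, and the cancellation $\alpha_k$ costs at most $C\Lambda^2\alpha_k$. Therefore
$$\cL\Gamma\ge\Lambda^{-2}\Gamma-C\Lambda^2\sum_k\alpha_k,\qquad\cL m=\sum_k(\E\zeta_{k,a}-\alpha_k).$$
On $\cR$, the sum of $a-\eta_j$ over any $\Lambda$ consecutive indices is at least $\delta\Lambda$, so $\Gamma\ge c\Lambda m$. Taking $C_1\ge C$, we obtain on $\cR$
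\begin{equation}\label{eq:glimm}
\cL F_a\le-c\Lambda^{-3}F_a+C_1\Lambda^2\sum_k\E\zeta_{k,a}.
\end{equation}

\emph{Step 2: the truncated energy.} Let $\kappa$ be the Stieltjes measure of $V_0'\wedge M$ on $(2\delta,\Lambda]\cap J$. Its mass is at most $2M$. Put
$$\Phi(u)=\int(u-a)_+\,\kappa(\mathrm da),\qquad\cF=\int F_a\,\kappa(\mathrm da).$$
Since $\int\zeta_{k,a}\,\kappa(\mathrm da)\le W_{\bar\eta_k}(U)$, Lemma \ref{lem:noise}(c) and \eqref{eq:glimm} give $\cL\cF\le-c\Lambda^{-3}\cF+C\Lambda^2N$ on $\cR$. On $\{\tau>t_0\}$ we have $\cF\le C\Lambda^3NM$ at time $t_0$, and $\cF\ge0$ at time $\tau$. It follows that $\E[\cF(X(t_1));\tau>t_1]\le C\Lambda^5N$. By the maximal inequality and Proposition \ref{prop:reg}, with probability $1-o(1)$, throughout $I$,
\begin{equation}\label{eq:energy}
X(t)\in\cR\qquad\text{and}\qquad\sum_k\Phi(\eta_k(t))\le\Lambda^4N.
\end{equation}
From now on we return to the original process.

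\emph{Step 3: the truncation is not felt.} Let $b_+=\sup\{u\in J:V_0'(u)\le M\}$, which exceeds $2\delta$ for $N$ large. We claim that with probability $1-o(1)$,
\begin{equation}\label{eq:wall}
\max_k\eta_k(t)\le b_+-1/M\qquad\text{for all }t\in I':=[t_1+2\Lambda,t_1+3\Lambda].
\end{equation}
If $b_+>\Lambda$, this follows from $X(t)\in\cR$. Otherwise, $\Phi(u)\ge\frac M2(u-b_+)$ for $u\in(b_+,\Lambda]\cap J$. So by \eqref{eq:energy} the quantities $p_k=b_++2N^2/M-\eta_k$ are nonnegative throughout $I$.

An update replaces $(p_k,p_{k+1})$ by $(\bar p-U,\bar p+U)$, where $\bar p$ is their average. By Lemma \ref{lem:noise}(c), with probability $1-o(1)$ no update in $I$ with $\bar p>0$ has $|U|\in[(1-N^{-2})\bar p,\bar p]$. Then both new values are always at least $\max(p_k,p_{k+1})/(2N^2)$.

Given $k$, there is $j$ with $|j-k|\le\Lambda$ and $\eta_j(t_1)\le\delta$, hence $p_j(t_1)\ge\delta$. Place a marker at $j$ at time $t_1$, move it one step towards $k$ whenever the corresponding pair is updated, and leave it at $k$ once it arrives. With probability $1-o(1)$, for all $j,k$ with $|j-k|\le\Lambda$, the marker arrives before time $t_1+2\Lambda$ and takes part in at most $7\Lambda$ updates during $I$. Thus on $I'$,
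$$p_k\ge\delta(2N^2)^{-7\Lambda}\ge(2N^2+1)/M,$$
which is \eqref{eq:wall}.

\emph{Step 4: conclusion.} We apply the same steps to the negative gradients, with $b_-=\inf\{u\in J:V_0'(u)\ge-M\}$. With probability $1-o(1)$, all gradients lie in $[b_-+1/M,b_+-1/M]$ throughout $I'$, and every site is updated during $I'$. For $2\delta\le u\le\Lambda$ with $u<b_+$ we have $V(u)\le\Phi(u)+C\Lambda$, and similarly on the negative side. So $H\le C\Lambda^4N$ on this event. Moreover, for $a\in[b_-+1/M,b_+-1/M]$ we have $W_a(u)\le2$ when $|u|<1/M$, and hence $\theta_a\le CM$.

Condition on the update times and consider the last update of each site, in chronological order. On our event, each of these $N-1$ values is drawn from a density bounded by $CM$ given the past. The law of $X(t_1+3\Lambda)$ restricted to the event therefore has Lebesgue density at most $(CM)^{N-1}$. The density of $\pi$ is $e^{-H}/q_N(0)\ge ce^{-H}$. The ratio is at most $e^{C\Lambda^4N}\le\exp(N^{3/2})$.\qed

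\subsection{Interlaced skeletons}\label{sec:skel}
Let $L$ now be any integer with $n_0\le L\le N/10$. For $r\in\{0,\dots,L-1\}$, consider the grid
$$\{0=u_0<\dots<u_n=N\}=\{0,N\}\cup\big((r+L\mathbb Z)\cap[L,N-L]\big).$$
The \emph{even skeleton} consists of the heights $x_{u_i}$ with $i$ even, and the \emph{odd skeleton} of those with $i$ odd, the endpoints being included in both. Each skeleton cuts the segment into blocks with lengths in $[L,4L]$. Let $\Pi$ and $\Pi'$ be the corresponding conditional expectations under $\pi$. By Proposition \ref{prop:poinc} and tensorization,
\begin{equation}\label{eq:blocks}
\|f-\Pi f\|^2+\|f-\Pi'f\|^2\le CL^2\cE(f).
\end{equation}
The joint density of the two skeletons, divided by the product of their densities, is
\begin{equation}\label{eq:ratio}
q_N(0)\,\frac{\prod_{\rm grid}q}{\prod_{\rm even}q\ \prod_{\rm odd}q}.
\end{equation}
Here each product runs over the blocks of the indicated partition, and a block of length $m$ and height increment $s$ contributes $q_m(s)$.

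Call a skeleton \emph{$y$-good} if each of its blocks has $|s|\le\delta m$ and if $\sum s^2\le yL$. The numerator of \eqref{eq:ratio} has $n$ block factors and the denominator has $n+1$. By Lemma \ref{lem:tilt}(d), the ratio is therefore at most $e^{C(y+N/L)}$ when both skeletons are $y$-good. If $\chi,\chi'$ are the indicators that the even, respectively odd, skeleton is $y$-good, we conclude that
\begin{equation}\label{eq:sup}
\|\chi'\Pi'\chi\Pi f\|_\infty\le e^{C(y+N/L)}\|f\|.
\end{equation}

Finally, let $Y_r(x)=L^{-1}\sum_i(x_{u_i}-x_{u_{i-1}})^2$. Write $x=x'+x''$, where $x'$ contains the modes $j\le N/L$. For each $r$ we have $Y_r(x')\le2|\nabla x'|_2^2$. The average of $Y_r(x'')$ over $r$ is at most $4L^{-2}|x''|_2^2$. Hence
\begin{equation}\label{eq:Y}
\frac1L\sum_rY_r(x)\le C\sum_j\min(\mu_j,L^{-2})\,\hat x_j^2.
\end{equation}

\subsection{Proof of Proposition \ref{prop:warm}}
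Constants may now depend on $a$. Let $h_0\le h\le N^{3/2}$, $T=N^2h^{-1/10}$ and $t\le s\le N^3-T$. We prove that
\begin{equation}\label{eq:step}
D_{s+T}(h^{9/10})\le D_s(h)+Ch^{-1/20}.
\end{equation}
Take $g$ admissible for $D_s(h)$ and put $g_u=e^{u\cL}g$, so that $g_u\pi\le P^x_{s+u}$. We have $-1\le\pi(g_u\log g_u)\le h$, and the derivative of this function of $u$ is at most $-4\cE(\sqrt{g_u})$. Thus
$$\frac1T\int_0^T\cE(\sqrt{g_u})\dd u\le\frac hT.$$
Let $L=\lfloor Nh^{-3/5}\rfloor$, which is at least $\Lambda$. Since $|\nabla S_{s+u}x|_2\le a$, \eqref{eq:Y} and Lemma \ref{lem:var} give
$$\frac1{TL}\int_0^T\sum_r\E\,Y_r(X(s+u))\dd u\le Ca^2+C\frac{N^2}T\sum_j\min\Big(1,\frac1{L^2\mu_j}\Big)\le Ch^{7/10}.$$
We can therefore choose $u\le T$ and $r$ such that $f=\sqrt{g_u}$ satisfies $L^2\cE(f)\le Ch^{-1/10}$, and $\E Y_r(X(s+u))\le Ch^{7/10}$.

Take $y=h^{4/5}$. Both skeletons are $y$-good on $\cR\cap\{Y_r\le y/2\}$. By Proposition \ref{prop:reg} and Markov's inequality,
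$$\|f-\chi f\|^2+\|f-\chi'f\|^2\le Ch^{-1/10}.$$
Let $\tilde f=\chi'\Pi'\chi\Pi f$. The four operators are contractions, so \eqref{eq:blocks} gives $\|f-\tilde f\|\le Ch^{-1/20}$. Hence $\pi(|g_u-\tilde f^2|)\le Ch^{-1/20}$. By \eqref{eq:sup}, $\tilde f^2\le\exp(Ch^{4/5})\le\exp(h^{9/10})$ if $h_0$ is large. The function $g_u\wedge\tilde f^2$ is then admissible for $D_{s+u}(h^{9/10})$, and \eqref{eq:step} follows.

Now fix $h\ge h_0$. Starting from Proposition \ref{prop:crude}, we iterate \eqref{eq:step} along $h_1=N^{3/2}$, $h_{i+1}=h_i^{9/10}$, as long as $h_i>h$. The total error is $C\sum_ih_i^{-1/20}\le C'h^{-1/20}$. The total time is $N^2\sum_ih_i^{-1/10}$, which is at most $N^2$ if $h_0$ is large.\qed

\section{Proof of the main results}\label{sec:proofs}

\subsection{The Gaussian limit}
Set $Z_j(x)=\sigma^{-1}\sqrt{2\mu_j}\,\hat x_j$, so that $\sum_jZ_j^2=\sigma^{-2}|\nabla x|_2^2$. Each $Z_j$ is $\sigma^{-1}$ times the scalar product of $\eta$ with a unit vector, and these vectors are orthogonal to each other and to the constants. By exchangeability, the $Z_j$ are centered and uncorrelated under $\pi$. Splitting the scalar product into two halves and using Lemma \ref{lem:tilt}(c), we also get $\pi(Z_j^4)\le C$. In particular $\pi(|x|_2^2)\le CN^2$.

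Let $\gamma$ be the standard Gaussian product measure on $\R^{\mathbb N}$. A \emph{test function} is a bounded continuous function of finitely many coordinates. For a finitely supported $\alpha\in\R^{\mathbb N}$ and $s\ge0$, put $\alpha_j(s)=e^{-\mu_jN^2s}\alpha_j$ and
$$G_s=\exp\Big(i\alpha(s)\cdot Z-\tfrac12\big(|\alpha|_2^2-|\alpha(s)|_2^2\big)\Big).$$

\begin{lemma}\label{lem:OU}
For fixed $\alpha$ and $s$, we have $\|e^{sN^2\cL}e^{i\alpha\cdot Z}-G_s\|\to0$. Moreover, under $\pi$, the finite-dimensional laws of $Z$ converge to those of $\gamma$.
\end{lemma}
\begin{proof}
Write $\alpha\cdot Z=\sum_k\beta_kx_k$. Then $\beta_k=O(N^{-3/2})$ and $\sigma^2\sum_k\beta_k^2=2\sum_j\mu_j\alpha_j^2$. By Taylor's formula,
$$\cL e^{i\alpha\cdot Z}=-e^{i\alpha\cdot Z}\Big(i\sum_j\mu_j\alpha_jZ_j+\frac12\sum_k\beta_k^2\,\E[\xi_k^2\mid\eta]\Big)+O(N^{-7/2})\quad\text{in }L^2(\pi).$$
The variable $\E[\xi_k^2\mid\eta]$ depends only on $(\eta_k,\eta_{k+1})$. Under $\nu_0^{\otimes N}$ it has all moments, and its mean is $\frac12\E(\eta_k-\eta_{k+1})^2=\sigma^2$. By Lemma \ref{lem:tilt}(c), applied to each half of the sum, replacing it by $\sigma^2$ costs $O(N^{-5/2})$ in $L^2(\pi)$. These bounds are uniform over bounded $\alpha$ with a given support. Hence $\|N^2\cL G_s-\partial_sG_s\|=O(N^{-1/2})$, and the first claim follows from Duhamel's formula. By stationarity, $\pi(e^{i\alpha\cdot Z})=\pi(G_s)+o(1)$. Letting $s\to\infty$ gives the second claim.
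\end{proof}

If $\|g_N\|\le1$, this lemma and a diagonal argument provide a subsequence and $F\in L^2(\gamma)$ such that $\pi(g_NG(Z))\to\gamma(FG)$ for every test function $G$. We call $F$ the \emph{weak limit} of $g_N$.

\begin{lemma}\label{lem:compact}
Suppose that $\|g_N\|\le1$, that $\cE(g_N)=O(N^{-2})$, and that $g_N$ has weak limit $F$. Then for every $R>0$,
$$\limsup_{N\to\infty}\pi\big(g_N^2;\,|x|_2\le RN\big)\le\|F\|_{L^2(\gamma)}.$$
\end{lemma}
\begin{proof}
We pass to subsequences freely, starting with one that attains the upper limit. Fix a large $K$ and use the grids of Section \ref{sec:skel} with $L=\lfloor N/K\rfloor$. Averaging over the shift $r$, we find a grid such that
$$\pi\Big(g_N^2\sum_ix_{u_i}^2;\,|x|_2\le RN\Big)\le2KR^2N.$$
We may assume that the number of points is constant and that each $u_i/N$ converges. Let $\chi,\chi'$ be continuous compactly supported functions, with values in $[0,1]$, of the even and odd skeletons divided by $\sqrt N$. Choose them equal to $1$ when all the rescaled heights are in $[-R',R']$. With $\tilde g_N=\chi'\Pi'\chi\Pi g_N$, \eqref{eq:blocks} gives
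$$\pi(g_N^2;|x|_2\le RN)\le\langle\chi'g_N,\chi g_N\rangle+\frac{2KR^2}{R'^2}=\langle g_N,\tilde g_N\rangle+O(1/K)+\frac{2KR^2}{R'^2}.$$
By Lemma \ref{lem:tilt}(b), the kernel \eqref{eq:ratio} converges to a continuous function, locally uniformly in the rescaled heights. By the Arzel\`a--Ascoli theorem, along a subsequence $\tilde g_N$ converges uniformly to a continuous compactly supported function of the rescaled odd skeleton.

Each $x_{u_i}/\sqrt N$ is a linear combination of the $Z_j$, whose coefficients are $O(1/j)$ and converge as $N\to\infty$. So for every $\gep>0$ there is a test function $G$ with $\limsup\|\tilde g_N-G(Z)\|\le\gep$. Since $\|\tilde g_N\|\le1$, we get
$$\limsup\langle g_N,\tilde g_N\rangle\le(1+\gep)\|F\|_{L^2(\gamma)}+\gep.$$
It remains to let $\gep\to0$, then $R'\to\infty$, and then $K\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We may take $c\le1$. Both terms in the statement are nonincreasing in $t$, and the second one vanishes asymptotically at $t=N^2\log N$. It is thus enough to consider sequences $x=x^N$ and $t=t^N\in[cN^2\log N,N^2\log N]$, and to prove convergence along a subsequence.

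Since $|\nabla x|_2^2\le4N^3$, there is $j_0=j_0(c)$ such that
$$\sum_{j>j_0}Z_j(S_{t/2}x)^2\to0.$$
By Lemma \ref{lem:var}, $\var Z_j(X(s))\le Cj^2$ for all $s$. Put $z^N_j=Z_j(S_tx)$. If $|z^N_j|\to\infty$ for some $j\le j_0$, then $\|P^x_t-\pi\|_{TV}\to1$ by Chebyshev's inequality, as required.

Otherwise we may assume that $z^N\to z$ in $\ell^2$, with $z$ supported on $\{1,\dots,j_0\}$. Let $\gamma_z$ be the translate of $\gamma$ by $z$. We have $|z|_2=\lim\sigma^{-1}|\nabla S_tx|_2$ and $\|\gamma_z-\gamma\|_{TV}=\erf(|z|_2/(2\sqrt2))$. Hence we must show that
\begin{equation}\label{eq:goal}
\|P^x_t-\pi\|_{TV}\to\|\gamma_z-\gamma\|_{TV}.
\end{equation}

For each fixed $s>0$, $|\nabla S_{t-(s+1)N^2}x|_2$ is bounded in $N$. By Proposition \ref{prop:warm}, for every $\gep\in(0,1)$ there is a constant $M\ge1$ such that, for $N$ large, some function $g$ satisfies
\begin{equation}\label{eq:g}
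0\le g\le M,\qquad g\pi\le P^x_{t-sN^2},\qquad\pi(g)\ge1-\gep.
\end{equation}
As $\gep$ is arbitrary, Lemma \ref{lem:OU} implies
$$\E e^{i\alpha\cdot Z(X(t))}=\E\,G_s(X(t-sN^2))+o(1).$$
The variable $\alpha(s)\cdot Z(X(t-sN^2))$ has mean $\alpha\cdot z^N$ and variance at most $C_\alpha e^{-s}$. Letting $N\to\infty$ and then $s\to\infty$, we see that the finite-dimensional laws of $Z(X(t))$ converge to those of $\gamma_z$. The lower bound in \eqref{eq:goal} follows, because total variation is lower semicontinuous under weak convergence.

For the upper bound, take $g$ as in \eqref{eq:g} with $s=1$, and let $g_N=e^{N^2\cL}g$. Then $0\le g_N\le M$ and $g_N\pi\le P^x_t$, and $\cE(g_N)\le M^2N^{-2}$ by the spectral theorem. Along a subsequence $g_N$ has a weak limit $F$, with $0\le F\le M$, $F\gamma\le\gamma_z$ and $\gamma(F)\ge1-\gep$. In particular, $\gamma(|F-\mathrm d\gamma_z/\mathrm d\gamma|)\le\gep$.

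Choose a Lipschitz test function $G$ with values in $[0,M]$ and $\|F-G\|_{L^2(\gamma)}\le\gep^2/M$. An update changes $G(Z)$ by $O(N^{-3/2}|\xi_k|)$, so $\cE(G(Z))=O(N^{-2})$. We apply Lemma \ref{lem:compact} to $(g_N-G(Z))/M$ and let $R\to\infty$, using that this function is bounded and that $\pi(|x|_2^2)\le CN^2$. We obtain $\limsup\|g_N-G(Z)\|\le\gep$. Therefore
$$\limsup2\|P^x_t-\pi\|_{TV}\le2\gep+\gamma(|G-1|)\le4\gep+2\|\gamma_z-\gamma\|_{TV}.$$
This proves \eqref{eq:goal}.\qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
At time $t=(\frac12\log N+s)/\lambda_N$, the modes $j\ge2$ are negligible, and uniformly in $x$,
$$|\nabla S_tx|_2=\sqrt{2\lambda_N/N}\,e^{-s}|\hat x_1|+o(1).$$
The upper envelope of the admissible interfaces is $N\min\{1,v_+k/N,|v_-|(1-k/N)\}$ for $0<k<N$, and it is a limit of admissible interfaces. The lower envelope is its image under $x_k\mapsto-x_{N-k}$. Hence $\sup|\hat x_1|\sim2\sqrt2\,bN^{3/2}/\pi$, and $\sup|\nabla S_tx|_2\to2\sqrt2\,be^{-s}$.
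\end{proof}

\subsection{Proof of Theorem \ref{th:gap}}
The convex case is contained in Proposition \ref{prop:poinc}. Suppose that the first statement fails for infinitely many $N$. As $f_N$ is proportional to $Z_1$, there are then functions $g_N$ of norm one, orthogonal to $1$ and $Z_1$, in the spectral subspace of $-\cL$ associated with $[0,(2-\gep)\lambda_N]$.

Fix $s>0$. We can write $g_N=e^{sN^2\cL}g_N'$, where $g_N'$ is orthogonal to $1$ and $Z_1$ and has norm at most $e^{(2-\gep)\lambda_NN^2s}$. By Lemma \ref{lem:OU},
$$\pi(g_Ne^{i\alpha\cdot Z})=\pi(g_N'G_s)+o(1).$$
Since $\mu_j\ge2\lambda_N$ for $j\ge2$ and $\pi(Z_j^4)\le C$, Taylor's formula shows that $G_s$ is within $C_\alpha e^{-2\lambda_NN^2s}$ of the span of $1$ and $Z_1$ in $L^2(\pi)$. Letting $N\to\infty$ and then $s\to\infty$, we find that $\pi(g_Ne^{i\alpha\cdot Z})\to0$ for all $\alpha$. Every weak limit of $g_N$ therefore vanishes. With $\Psi(x)=1+N^{-2}|x|_2^2$, Lemma \ref{lem:compact} gives
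$$\pi(g_N^2/\Psi)\to0.$$

Now let $t=sN^2$ and $K=N^{-2}\int_t^{t+N^2}e^{u\cL}\dd u$. Summing the second bound of Lemma \ref{lem:var} over $j$, and using $\sum_j\mu_j^{-1}\le CN^2$, we get
$$K\Psi\le(e^{-2\lambda_Nt}+C/N)\Psi+C.$$
The kernel $K$ is nonnegative and reversible, so $\langle g,Kg\rangle\le\pi(g^2K\Psi/\Psi)$ for all $g$. Consequently
$$e^{-(2-\gep)\lambda_N(t+N^2)}\le\langle g_N,Kg_N\rangle\le e^{-2\lambda_Nt}+o(1).$$
As $\lambda_NN^2\to\pi^2/2$, this is false when $\gep s>2-\gep$.\qed

\subsection{Proof of Theorem \ref{th:simplex}}
Only $\alpha<1$ needs attention. The assumption $V\in\cV$ was used to prove Lemmas \ref{lem:noise} and \ref{lem:tilt}, Step 1 of Proposition \ref{prop:poinc}, and Proposition \ref{prop:crude}. Part (c) of Lemma \ref{lem:noise} was used only in the last of these. We check the other statements directly.

Here $U=(1+a)(2B-1)$ with $B$ of law Beta$(\alpha,\alpha)$, which gives Lemma \ref{lem:noise}(a,b). Under $\nu_a$, the variable $1+\eta$ is a multiple of a Gamma$(\alpha)$ variable, with $\sigma_a=(1+a)/\sqrt\alpha$. So Lemma \ref{lem:tilt} holds, by Stirling's formula for part (b). The gap for $\pi_{n,a}$ does not depend on $a$ by scaling, and it is positive for each $n$ \cite{CQS26}. Hence $\vartheta(n)<\infty$.

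In the proof of Proposition \ref{prop:crude} we skip Steps 1 and 2, because $V\le C\Lambda$ for all gradients of a configuration in $\cR$. We run the marker argument of Step 3 with $p_k=1+\eta_k>0$, starting from a site $j$ with $\eta_j(t_1)\ge-\delta$. With probability $1-o(1)$, every update in $I$ has $\min(B,1-B)\ge N^{-2/\alpha}$. It follows that $p_k\ge1/M$ on $I'$ for all $k$. At a value for which both new $p$'s are at least $1/M$, the resampling density is at most $CM$. Step 4 then applies unchanged. Finally, $\sigma^2=1/\alpha$ and $b=1/2$.\qed

\end{document}
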